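\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fp}{\mathfrak p}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remas}[prop]{Remarks}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\title[Quintic fourfolds]{Quintic fourfolds with a \\ decomposition of the diagonal}
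\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are smooth complex quintic fourfolds with an integral
Chow decomposition of the diagonal, and that they are dense among sums of
three binary forms. These hypersurfaces are birationally superrigid, yet
their Chow group of zero-cycles is universally trivial. The same construction
gives smooth quintics with a decomposition of the diagonal in every dimension
where quintics are Fano.
\end{abstract}

\maketitle

A smooth projective complex variety $X$ of dimension $n$ has a
{\em decomposition of the diagonal} if
\[ \Delta_X = X\times o + Z \quad \text{in } \CH_n(X\times X), \]
where $o$ is a point and the support of $Z$ does not dominate the first factor.
Stably rational varieties have this property, and its failure is one of the main
tools for proving stable irrationality; \cite{Sch} is a recent survey.
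It fails for very general quartic threefolds \cite{CTP}, for very general
quintic fourfolds \cite{Tot}, and for very general hypersurfaces of degree
at least five in every dimension \cite{Hot}.

Much less is known about special hypersurfaces. The smooth examples of degree
$d\ge 3$ with a decomposition of the diagonal that we have found in the
literature are of two kinds:
\begin{itemize}
\item Special cubics. These include the rational ones, those of Voisin
\cite{Voi} and Colliot-Th\'el\`ene \cite{CT}, and the stably rational cubics of
Tschinkel and Zhang \cite{TZ}.
\item Fermat hypersurfaces of prime degree $d$ and dimension $n\ge 2d-4$,
by a theorem of Fiammengo and L\"uders \cite[Thm.~1.7]{FL}.
For quintics this requires $n\ge 6$.
\end{itemize}
This leaves open whether a decomposition can exist at the edge of the Fano
range, $d=n+1\ge 4$. The hypersurfaces there are very far from rational: every
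smooth quintic fourfold, for instance, is birationally superrigid \cite{Puk}.
We show that it can. Let $\cU\subset \bC^6$ be the space of binary quintic
forms without repeated factors.

\begin{theo} \label{theo:main}
There is a subset $\cU'\subset \cU$, dense in the Euclidean topology,
such that for all $\varphi_1,\varphi_2,\varphi_3\in \cU'$ and all $n\ge 4$,
the smooth quintic $X\subset \bP^{n+1}$ defined by
\begin{equation} \label{eqn:quintic}
\varphi_1(x_1,y_1)+\varphi_2(x_2,y_2)+\varphi_3(x_3,y_3)
+\sum_{j=1}^{n-4} z_j^5=0
\end{equation}
has a decomposition of the diagonal.
\end{theo}

A nonzero holomorphic $n$-form rules out a decomposition of the diagonal
\cite{BS}, so the range of dimensions is optimal:

\begin{coro}
Smooth complex quintic hypersurfaces of dimension $n\ge 1$ with a decomposition
of the diagonal exist if and only if $n\ge 4$.
\end{coro}

The cone over $X$ is fibered in products of three plane curves, which are
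twists of the curves $w^5=\varphi_i(x,y)$. We choose the $\varphi_i$ so that
their Jacobians are equivariantly isogenous to products of Jacobians of
genus-two curves, by isogenies of degree prime to $30$. For the study of
zero-cycles we may then replace each plane quintic by these genus-two curves.
The varieties that result have a second fibration, in surfaces of degree at most
three, and this removes the torsion at the prime five. The idea of working
with a dense set of isogenies whose degree is prime to the possible torsion
is due to Voisin \cite{Voi}, who used it for intermediate Jacobians of cubic
threefolds. Here it is applied to the generic fiber of a fibration.

Section~\ref{sect:corr} explains how correspondences between generic fibers
control zero-cycles on total spaces. Section~\ref{sect:aux} treats the
varieties built from genus-two curves. The isogenies are found by Hodge theory
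in Section~\ref{sect:jac}, and the proof of Theorem~\ref{theo:main} is
completed in Section~\ref{sect:proof}.

\section{Torsion orders and generic fibers}
\label{sect:corr}

Let $V$ be a smooth projective geometrically integral variety over a field $k$
of characteristic zero. Put $K=k(V)$ and let $\delta_V\in V(K)$ be the
generic point. We call a class in $\CH_0(V_K)$ {\em constant} if it comes from
$\CH_0(V)$. The {\em torsion order} $\Tor(V)$ is the order of $\delta_V$ modulo
constant classes. We use the following facts; see \cite{CL} and
\cite[\S 2]{Sch}.
\begin{itemize}
\item $V$ has a decomposition of the diagonal if and only if $\Tor(V)=1$.
\item If $\Tor(V)$ is finite, it annihilates the degree-zero part of
$\CH_0(V_{k'})$ for every field extension $k'/k$.
\item $\Tor(V)$ is a stable birational invariant. We define it for an
arbitrary complex variety by passing to a smooth projective model.
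\item (Roitman's bound.) If $V\subset \bP^{n+1}_k$ is a smooth hypersurface of
degree $d\le n+1$, then $\Tor(V)$ divides $d!$.
\end{itemize}
A {\em correspondence} from $V$ to $W$ is a class in $\CH_{\dim V}(V\times W)$.
It acts on zero-cycles over every extension of $k$.

Let $F$ be a finitely generated extension of $\bC$. A {\em total space} of an
$F$-variety $V$ is a complex variety $\cV$ with function field $F(V)$.

\begin{prop} \label{prop:compare}
Let $V,W_1,\dotsc,W_r$ be smooth projective geometrically integral varieties
over $F$, with total spaces $\cV,\cW_1,\dotsc,\cW_r$, and put $K=F(V)$.
Suppose there are an integer $m\ge 1$ and correspondences $\alpha_j$ from $V$
to $W_j$ and $\beta_j$ from $W_j$ to $V$ such that
\[ \sum_j \beta_{j*}\alpha_{j*}\delta_V = m\,\delta_V
\quad\text{in } \CH_0(V_K). \]
If each $\Tor(\cW_j)$ divides an integer $N\ge 1$, then $\Tor(\cV)$ divides
$mN$.
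\end{prop}
\begin{proof}
Let $B$ be a projective complex variety with function field $F$. By resolution
of singularities, we may assume that $\cV$ and the $\cW_j$ are smooth and
projective and map to $B$ with generic fibers $V$ and $W_j$. The inclusion
$F\subset K$ defines a $K$-point of $B$. Taking fibers over it gives closed
immersions
\[ i\colon V\otimes_F K \to \cV\otimes_{\bC}K, \qquad
i_j\colon W_j\otimes_F K \to \cW_j\otimes_{\bC}K, \]
and $i(\delta_V)=\delta_{\cV}$.

Represent $\beta_j$ by a cycle and let $\bar\beta_j$ be its closure in
$\cW_j\times_B\cV\subset \cW_j\times \cV$. This is a correspondence from
$\cW_j$ to $\cV$ over $\bC$. We claim that
\begin{equation} \label{eqn:compatible}
i_*\beta_{j*}=\bar\beta_{j*}i_{j*} \quad\text{on } \CH_0(W_j\otimes_F K).
\end{equation}
Indeed, there is a dense open subset $U\subset \cW_j$ over which each component
of $\bar\beta_j$ is empty or finite \'etale. By the moving lemma for
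zero-cycles, it suffices to check (\ref{eqn:compatible}) on a closed point $y$
of $(U\cap W_j)\otimes_F K$. There both sides are given by the image in $\cV_K$
of the fiber of $\bar\beta_j$ over $y$.

Let $\gamma_j=i_{j*}\alpha_{j*}\delta_V$ and choose $o_j\in \cW_j(\bC)$.
The hypothesis on $N$ gives $N\gamma_j=N\deg(\gamma_j)\,o_j$. Hence
\[ mN\delta_{\cV}=N\sum_j \bar\beta_{j*}\gamma_j
= N\sum_j \deg(\gamma_j)\,\bar\beta_{j*}o_j, \]
which is constant.
\end{proof}

We record two known special cases; for the second, compare \cite[\S 4]{FL}.

\begin{coro} \label{coro:standard} \hfill
\begin{enumerate}
\item If $\cW\dashrightarrow \cV$ is a dominant rational map of complex
varieties of finite degree $m$, then $\Tor(\cV)$ divides $m\Tor(\cW)$.
\item If $F$ is purely transcendental over $\bC$ and $V$ is a smooth conic or a
smooth cubic surface over $F$, then $\Tor(\cV)$ divides $2$ or $6$,
respectively.
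\end{enumerate}
\end{coro}
\begin{proof}
For (1), take $F=\bC$, let $\beta_1$ be the graph of the map between smooth
projective models, and let $\alpha_1$ be its transpose. For (2), let $m$ be $2$
or $6$. By Roitman's bound, $m\delta_V$ comes from a class
$\beta_1\in \CH_0(V)$. Take $W_1=\Spec F$ and $\alpha_1=[V]$.
\end{proof}

For curves, the correspondences we need come from Jacobians.

\begin{prop} \label{prop:curves}
Let $C,E_1,\dotsc,E_r$ be smooth projective geometrically integral curves over
$F$, each with an $F$-point. Suppose there are $F$-homomorphisms
$f_j\colon J(C)\to J(E_j)$ and $g_j\colon J(E_j)\to J(C)$ with
$\sum_j g_jf_j=m$. Then $m\Delta_C$ is a sum of correspondences, each of which
factors through one of the $E_j$.
\end{prop}
\begin{proof}
For curves $C$ and $E$ with $F$-points, the action of correspondences on
Jacobians gives an exact sequence \cite[Cor.~6.3]{Mil}
\[ 0\to \Pic C\oplus \Pic E\to \Pic(C\times E)\to \Hom_F(J(C),J(E))\to 0. \]
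Lift $f_j$ and $g_j$ to correspondences $\alpha_j$ and $\beta_j$. The sequence
for $E=C$ shows that
\[ m\Delta_C=\sum_j \beta_j\circ\alpha_j + a\times C + C\times b \]
for some divisors $a,b$ on $C$. If $o\in E_1(F)$, then
\[ a\times C=(o\times C)\circ(a\times E_1), \qquad
C\times b=(E_1\times b)\circ (C\times o), \]
so the last two terms factor through $E_1$.
\end{proof}

\section{Auxiliary hypersurfaces}
\label{sect:aux}

Fix $n\ge 4$. For $e=(e_1,e_2,e_3)\in\{1,2\}^3$, let $Y_e\subset \bA^{n+2}$ be
the hypersurface
\begin{equation} \label{eqn:Y}
\sum_{i=1}^3 s_i^5\,t_i^{e_i}(t_i+1)+\sum_{j=1}^{n-4}z_j^5=0.
\end{equation}

\begin{theo} \label{theo:aux}
We have $\Tor(Y_e)=1$ for every $e$.
\end{theo}

Following Colliot-Th\'el\`ene's strategy for cubics \cite{CT}, we find two
coprime bounds for the torsion order. The first comes from the Fermat quintic
$\Phi\subset\bP^{n+1}$. The substitution
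\begin{equation} \label{eqn:monomial}
s_i=v_i^{e_i+1}/u_i^{e_i}, \qquad t_i=u_i^5/v_i^5
\end{equation}
turns $s_i^5t_i^{e_i}(t_i+1)$ into $u_i^5+v_i^5$. It defines an isogeny of tori
of degree $5^3$, under which the preimage of $Y_e$ is the cone over $\Phi$.
No variable divides the equation (\ref{eqn:Y}), so this also shows that $Y_e$
is irreducible.

For $\Phi$ we use the group-ring method of Inose and Mizukami \cite{IM}, which
was applied to torsion orders of Fermat hypersurfaces in \cite{FL}.

\begin{prop} \label{prop:fermat}
$\Tor(\Phi)$ divides $5^n$.
\end{prop}
\begin{proof}
Write $\Phi=\{u_1^5+\dotsb+u_{n+2}^5=0\}$. The group
$G=\mu_5^{n+2}/\mu_5\simeq(\bZ/5\bZ)^{n+1}$ acts faithfully on $\Phi$, with
quotient the hyperplane $\Pi=\{\sum y_j=0\}$, where $y_j=u_j^5$.

We first show that $\Phi/H$ is rational for every subgroup $H\subset G$ of
index five. Its function field is generated over $\bC(\Pi)$ by a monomial
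$\xi=\prod u_j^{k_j}$ with $\sum k_j=0$. Among any five integers, some nonempty
subcollection has sum divisible by five. As $n+2\ge 6$, there is a nonempty
proper subset $I$ of the indices with $\sum_{j\in I}k_j\equiv 0 \pmod 5$.
Multiplying $\xi$ by a power of $y_j/y_{j'}$, with $j\in I$ and $j'\notin I$,
we may assume that
\[ \sum_{j\in I}k_j=\sum_{j\notin I}k_j=0. \]
Let $M$ be the group of Laurent monomials in the $y_j$ that have degree zero
both in the variables indexed by $I$ and in the others. It has rank $n$. It
generates $\bC(\Pi)$, because the equation of $\Pi$ determines the relative
scale of the two sets of variables. Since $\xi^5\in M$, the group of Laurent
monomials in the $u_j$ generated by $M$ and $\xi$ is again free of rank $n$.
Thus $\bC(\Phi/H)$ is generated by $n$ elements, and $\Phi/H$ is rational.

Put $N_H=\sum_{h\in H}h\in\bZ[G]$. If $H$ has index one or five, the quotient
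map is a rational map $q\colon\Phi\dashrightarrow\bP^n$. The transpose of its
graph sends $q(\delta_\Phi)$ to $N_H\delta_\Phi$. As $q(\delta_\Phi)$ is
rationally equivalent to a complex point, $N_H\delta_\Phi$ is constant.
Counting the subgroups of index five that contain a given element, we find
\[ \sum_{[G:H]=5}N_H=5^n+\frac{5^n-1}{4}\,N_G. \]
Therefore $5^n\delta_\Phi$ is constant.
\end{proof}

\begin{prop} \label{prop:six}
$\Tor(Y_e)$ divides $6$.
\end{prop}
\begin{proof}
Put $c_i=s_i^5$ for $i=1,2,3$, and $c_0=\sum z_j^5$. We may assume
$e_1\le e_2\le e_3$.

If $e_1=e_2=1$, then (\ref{eqn:Y}) reads
\[ c_1(t_1+\tfrac12)^2+c_2(t_2+\tfrac12)^2
=\tfrac14(c_1+c_2)-c_3t_3^{e_3}(t_3+1)-c_0. \]
This defines a smooth conic over $\bC(s,t_3,z)$, so $\Tor(Y_e)$ divides $2$ by
Corollary~\ref{coro:standard}.

If $e=(1,2,2)$, pass to the triple cover given by $s_2=s_3\rho^3$, and write
$\gamma=\rho^5$ and $t_3=v-\gamma t_2$. Then $c_2=c_3\gamma^3$, the terms in
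$t_2^3$ cancel, and the equation becomes
\[ c_1(t_1^2+t_1)+c_3Q(t_2)+c_0=0, \]
where $Q$ is a quadratic polynomial over $\bC(\rho,v)$ with leading coefficient
$\gamma^2(3v+\gamma+1)$. After completing both squares, the constant term is
$-c_1/4$ plus a quantity independent of $s_1$, hence is nonzero. So we have a
smooth conic over $\bC(s_1,s_3,\rho,v,z)$. The two parts of
Corollary~\ref{coro:standard} show that $\Tor(Y_e)$ divides $3\cdot 2$.

If $e=(2,2,2)$, then $Y_e$ is a total space of the cubic surface
\[ \sum_{i=1}^3 c_i(t_i^3+t_i^2t_0)+c_0t_0^3=0 \]
over $\bC(s,z)$. When $n=4$ we have $c_0=0$, and projection from the double
point $t_1=t_2=t_3=0$ shows that $Y_e$ is rational. When $n>4$ the surface is
smooth. Indeed, its plane section $t_0=0$ is smooth. A singular point with
$t_0=1$ would have $t_i\in\{0,-2/3\}$ for $i=1,2,3$, and would give a relation
$c_0+\frac{4}{27}\sum_{i\in I}c_i=0$ for some $I\subset\{1,2,3\}$. There is no
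such relation, and Corollary~\ref{coro:standard} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:aux}]
The cone over $\Phi$ is birational to $\Phi\times\bP^1$ and dominates $Y_e$
with degree $5^3$, by (\ref{eqn:monomial}). Proposition~\ref{prop:fermat} and
Corollary~\ref{coro:standard} show that $\Tor(Y_e)$ divides $5^{n+3}$. It also
divides $6$ by Proposition~\ref{prop:six}.
\end{proof}

\section{Jacobians of cyclic quintic curves}
\label{sect:jac}

For $\varphi\in\cU$, consider the smooth projective curves with affine
equations
\[ C_\varphi\colon w^5=\varphi(t,1), \qquad
D_1\colon w^5=t(t+1), \qquad D_2\colon w^5=t^2(t+1). \]
Their genera are $6$, $2$ and $2$. Let $\zeta=\exp(2\pi\sqrt{-1}/5)$, and let
$\sigma$ act on each curve by $(t,w)\mapsto(t,\zeta^{-1}w)$.

\begin{defi} \label{defi:admissible}
A form $\varphi\in\cU$ is {\em admissible} if there are $\sigma$-equivariant
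homomorphisms
\[ J(C_\varphi)\xrightarrow{\ f\ } J(D_1)\times J(D_1)\times J(D_2)
\xrightarrow{\ g\ } J(C_\varphi) \]
such that $gf$ is multiplication by a positive integer prime to $30$.
\end{defi}

\begin{theo} \label{theo:dense}
The admissible forms are dense in $\cU$ for the Euclidean topology.
\end{theo}

The periods of the curves $C_\varphi$ were studied by Shimura \cite{Shi} and by
Deligne and Mostow \cite{DM}. Members with complex multiplication are known to
be dense in this family, a fact that Viehweg and Zuo \cite{VZ} applied to
quintic threefolds. We also need to control the degree of the isogeny, so we
work with the integral lattice.

Each of our curves has quotient $\bP^1$ by $\sigma$. Its first integral
cohomology is therefore a torsion-free module over $\cO=\bZ[\zeta]$, with
$\zeta$ acting as $\sigma^*$. It is free, since $\cO$ is a principal ideal
domain. The rank is three for $C_\varphi$ and one for $D_1$ and $D_2$.

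The holomorphic forms on which $\sigma^*$ acts by $\zeta^k$ are those of the
shape $r(t)\,dt/w^k$. By the Chevalley--Weil formula, they span a space of
dimension $-1+\sum_i\langle ka_i/5\rangle$. Here the $a_i$ are the exponents at
the branch points, including infinity when it is one, and $\langle\ \rangle$
denotes the fractional part. This gives:
\begin{equation} \label{eqn:table}
\begin{array}{c|c|cccc}
 & (a_i) & k=1 & k=2 & k=3 & k=4 \\
\hline
C_\varphi & (1,1,1,1,1) & 0 & 1 & 2 & 3 \\
D_1 & (1,1,3) & 0 & 0 & 1 & 1 \\
D_2 & (2,1,2) & 0 & 1 & 0 & 1
\end{array}
\end{equation}

Fix an open ball $\Omega\subset\cU$. For $\varphi\in\Omega$, we identify the
groups $H^1(C_\varphi,\bZ)$ with a single $\cO$-module $L$, with cup product
$\psi$. Write
\[ L\otimes\bC=V_1\oplus V_2\oplus V_3\oplus V_4, \]
where $V_k$ is the $\zeta^k$-eigenspace of $\sigma^*$, and let $v_k$ denote the
component in $V_k$ of a vector $v$. Each $V_k$ has dimension three. It is
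complex conjugate to $V_{5-k}$, and dual to it under $\psi$. By
(\ref{eqn:table}) we have a holomorphic map
\[ \ell\colon\Omega\to\bP(V_2)\simeq\bP^2, \qquad
\ell(\varphi)=H^{1,0}(C_\varphi)\cap V_2. \]

\begin{prop} \label{prop:open}
The image of $\ell$ has nonempty interior.
\end{prop}
\begin{proof}
As $H^{1,0}(C_\varphi)$ is isotropic for $\psi$, (\ref{eqn:table}) shows that it
is the sum of $\ell(\varphi)$, the annihilator of $\ell(\varphi)$ in $V_3$, and
$V_4$. By the Torelli theorem, $\ell(\varphi)$ determines the isomorphism class
of $C_\varphi$. This curve has finitely many automorphisms, so it determines
the branch points of $C_\varphi\to\bP^1$ up to finitely many projective
equivalence classes. Thus each fiber of $\ell$ lies in finitely many
$\GL_2(\bC)$-orbits and has dimension at most four. Since $\dim\Omega=6$, the
map $\ell$ has rank two at some point.
\end{proof}

The different of $\cO$ is generated by $\theta=(\zeta-\zeta^{-1})^3$, and
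$\bar\theta=-\theta$. There is therefore a unique pairing
$h\colon L\times L\to\cO$ with
\[ \psi(\alpha x,y)=\Tr_{\bQ(\zeta)/\bQ}\bigl(\alpha\,\theta^{-1}h(x,y)\bigr)
\quad\text{for all }\alpha\in\cO. \]
Since $\psi$ is alternating, unimodular and $\sigma$-invariant, $h$ is a
unimodular Hermitian form. It is linear in the first variable.

\begin{prop} \label{prop:vectors}
Let $S$ be the set of $v\in L$ such that $h(v,v)$ is a unit modulo $30$. The
lines $\bC v_2$, for $v\in S$, are dense in $\bP(V_2)$.
\end{prop}
\begin{proof}
We first check that $S$ is nonempty. The primes of $\cO$ dividing $30$ are
$(2)$, $(3)$ and $(1-\zeta)$. Let $\fp$ be one of them, and suppose
$h(x,x)\in\fp$ for all $x\in L$. Expanding $h(x+y,x+y)$ shows that
$\tau+\bar\tau\in\fp$ for every value $\tau=h(x,y)$. By unimodularity we can
take $\tau=\zeta$. This is a contradiction, since $\zeta+\zeta^{-1}$ is a unit.
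The Chinese remainder theorem now provides a vector $u\in S$, and then
$u+30L\subset S$.

Given $x\in L\otimes\bR$, choose vectors $y^{(r)}\in L$ with $y^{(r)}/r\to x$.
Then $(u+30y^{(r)})/30r\to x$. Thus the real multiples of vectors in $S$ are
dense in $L\otimes\bR$. The projection $L\otimes\bR\to V_2$ is surjective, as
it sends $\xi+\bar\xi$ to $\xi$ for $\xi\in V_2$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:dense}]
By Propositions~\ref{prop:open} and~\ref{prop:vectors}, there are
$\varphi\in\Omega$ and $v\in S$ with $\ell(\varphi)=\bC v_2$. As $\Omega$ is
arbitrary, it suffices to show that this $\varphi$ is admissible. Give $L$ the
Hodge structure of $C_\varphi$.

The space $\cO v\otimes\bC$ has basis $v_1,v_2,v_3,v_4$. The vectors $v_2$ and
$v_4$ have type $(1,0)$, and their conjugates $v_3$ and $v_1$ have type $(0,1)$.
So $\cO v$ is a Hodge substructure of $L$, and so is its $\psi$-orthogonal
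complement
\[ L'=\{x\in L : h(x,v)=0\}. \]
Let $c=h(v,v)$, and let $m$ be its norm to $\bQ$. Then $m$ is a positive
integer, prime to $30$ and divisible by $c$ in $\cO$. For $x\in L$ we have
$cx-h(x,v)v\in L'$, and hence
\begin{equation} \label{eqn:index}
mL\subset L'\oplus\cO v\subset L.
\end{equation}

The $\cO$-module $L'$ is free of rank two. By (\ref{eqn:table}), its part of
type $(1,0)$ is the sum of its $\zeta^3$- and $\zeta^4$-eigenspaces. The same
holds for $H^1(D_1,\bZ)^{\oplus 2}$. Therefore any isomorphism of
$\cO$-modules
\[ L'\simeq H^1(D_1,\bZ)^{\oplus 2} \]
is an isomorphism of Hodge structures. In the same way, using the eigenvalues
$\zeta^2$ and $\zeta^4$, we get an $\cO$-linear isomorphism of Hodge structures
$\cO v\simeq H^1(D_2,\bZ)$.

The inclusion $L'\oplus\cO v\to L$ is now the pullback under a homomorphism
$f\colon J(C_\varphi)\to J(D_1)^2\times J(D_2)$. By (\ref{eqn:index}),
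multiplication by $m$ maps $L$ to $L'\oplus\cO v$, and this is the pullback
under a homomorphism $g$ in the other direction. Both maps of lattices are
$\cO$-linear, so $f$ and $g$ are $\sigma$-equivariant, and $gf=m$.
\end{proof}

\section{Decomposing the diagonal}
\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Let $\cU'$ be the set of admissible forms, which is dense by
Theorem~\ref{theo:dense}. Fix $\varphi_1,\varphi_2,\varphi_3\in\cU'$, with
integers $m_1,m_2,m_3$ prime to $30$ as in Definition~\ref{defi:admissible}.
The two partial derivatives of $\varphi_i$ vanish together only at the origin,
so $X$ is smooth. Let $\hat X\subset\bA^{n+2}$ be the cone over $X$; it has the
same torsion order as $X$.

Setting $a_i=\varphi_i(x_i,y_i)$ defines a dominant morphism
\[ \hat X\to B=\Bigl\{a_1+a_2+a_3+\sum_{j=1}^{n-4}z_j^5=0\Bigr\}
\subset\bA^{n-1}. \]
Let $F=\bC(B)$. If $E$ is one of the curves $w^5=P(t)$ of
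Section~\ref{sect:jac} and $a\in F^*$, let $E^{a}$ be the smooth projective
$F$-curve with affine equation $aw^5=P(t)$. It has an $F$-point, with $w=0$ and
$t$ a simple root of $P$. The generic fiber of $\hat X\to B$ is the product of
the affine curves $\varphi_i(x_i,y_i)=a_i$. Putting $t_i=x_i/y_i$ and
$w_i=1/y_i$, we see that $\hat X$ is a total space of
\[ V=C_{\varphi_1}^{a_1}\times C_{\varphi_2}^{a_2}\times C_{\varphi_3}^{a_3}. \]
For $e\in\{1,2\}^3$, let
\[ W_e=D_{e_1}^{a_1}\times D_{e_2}^{a_2}\times D_{e_3}^{a_3}. \]
On $W_e$ we have $a_i=s_i^5t_i^{e_i}(t_i+1)$, where $s_i=1/w_i$. Substituting
this into the equation of $B$ shows that $Y_e$ is a total space of $W_e$.

Over $F(\sqrt[5]{a})$, the map $(t,w)\mapsto(t,\sqrt[5]{a}\,w)$ identifies
$E^a$ with $E$. The resulting Galois cocycle takes values in
$\langle\sigma\rangle$, and it is the same for all the curves $E$. Hence the
$\sigma$-equivariant homomorphisms of Definition~\ref{defi:admissible} descend
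to $F$-homomorphisms
\[ J(C_{\varphi_i}^{a_i})\to J(D_1^{a_i})\times J(D_1^{a_i})\times J(D_2^{a_i})
\to J(C_{\varphi_i}^{a_i}) \]
with composition $m_i$. By Proposition~\ref{prop:curves}, $m_i$ times the
diagonal of $C_{\varphi_i}^{a_i}$ is a sum of correspondences, each factoring
through $D_1^{a_i}$ or $D_2^{a_i}$. Taking the exterior product of these three
identities, we obtain
\[ m_1m_2m_3\,\Delta_V=\sum_j\beta_j\circ\alpha_j, \]
where each $\alpha_j$ is a correspondence from $V$ to some $W_e$, and $\beta_j$
goes from that $W_e$ back to $V$.

Theorem~\ref{theo:aux} gives $\Tor(Y_e)=1$ for all $e$. By
Proposition~\ref{prop:compare}, $\Tor(X)$ divides $m_1m_2m_3$, which is prime
to $30$. Since $n\ge 4$, Roitman's bound shows that $\Tor(X)$ also divides
$5!=120$. Therefore $\Tor(X)=1$.
\end{proof}

\begin{remas}
(a) The torsion order of a very general quintic fourfold is divisible by $10$
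\cite{Tot,CL}. Theorem~\ref{theo:main} shows that it drops to one on certain
smooth members of the family. In particular, no obstruction to decomposing the
diagonal can show that {\em all} smooth quintic fourfolds are stably irrational.

(b) Our examples are defined over number fields. If $\varphi$ is admissible,
then $J(C_\varphi)$ is isogenous to an abelian variety over $\overline{\bQ}$,
so it is defined over $\overline{\bQ}$ together with its polarization. By the
Torelli theorem the same holds for $C_\varphi$ and its automorphisms. Thus
$\varphi$ has algebraic coefficients after a linear change of variables. The
proof does not produce these coefficients explicitly.

(c) We do not know whether our quintics are stably rational. Nor does the
argument settle the corresponding question for quartic threefolds. It depends
on two features of degree five: the cohomology of $C_\varphi$ is a module over
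a Dedekind domain, and the period map $\ell$ has open image near some point.
\end{remas}

\end{document}
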